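# The Kolmogorov-Sinai Entropy of Hard Spheres in High Dimensions, to All Orders in the Density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Kolmogorov-Sinai entropy of the deterministic hard-sphere gas in equilibrium in the limit of large dimension $d$. For all packing fractions $\varphi$ with $2^d\varphi=o(d)$, and uniformly in the volume, the entropy per particle is asymptotic to $(d-1)H(\nu)$. Here $\nu$ is the reduced collision frequency and $H$ is given by an explicit variational formula. At low density $H=\frac\nu2[-\ln\nu+b+O(\nu)]$ with $1.368<b<1.378$, which lies above the large-$d$ values of the existing approximations. At higher density $H\sim\pi^{1/4}\nu^{1/2}$, and all but a vanishing fraction of the positive Lyapunov exponents become equal. Molecular chaos is proved in this limit rather than assumed.

&nbsp;

The Kolmogorov-Sinai (KS) entropy $h_{KS}$ of a hard-sphere gas equals the sum of its positive Lyapunov exponents. Van Beijeren, Dorfman, Posch and Dellago [1] used kinetic theory to obtain the expansion

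$$h_{KS}/N=a\nu[-\ln\tilde n+b+O(\tilde n)],\qquad a=(d-1)/2,\tag{1}$$

in the reduced density $\tilde n$. Their simulations confirmed $a$ but not $b$, and they traced the discrepancy to the neglect of the position deviations left by earlier collisions. The calculation was later recast in terms of the BBGKY hierarchy [2]. De Wijn [3], and de Wijn and van Beijeren [4], found much better values of $b$, though by uncontrolled approximations. These calculations assume molecular chaos and stop at the second term of Eq. (1). Rigorous work has supplied general formulas and bounds [5,6].

The thermodynamics and the single-particle dynamics of hard spheres are known to simplify as $d\to\infty$ [7,8], and the Lyapunov spectrum of the many-dimensional Lorentz gas has been found by kinetic theory [9]. Here we show that the KS entropy of the interacting gas can be computed exactly in this limit. We keep all position deviations, and the answer covers the whole crossover from the logarithmic law (1) to a square-root law.

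We consider spheres of unit mass and diameter, at unit temperature, on a cubic torus of side $L$. The gas is in grand canonical equilibrium with activity $z$, density $n$ and mean particle number $\bar N=nL^d$. We put $\rho=n\omega_d=2^d\varphi$, where $\omega_d$ is the volume of the unit ball, and write $\nu$ for the collision frequency per particle. We use the standard facts that almost every trajectory has only binary, transversal collisions, finitely many in finite time, and that mean sums over collisions are integrals against the equilibrium flux [10].

At a collision with normal $\hat n$ and incoming relative velocity $g$, the normal speed $k=|\hat n\cdot g|$ has density $p(k)=\frac k2e^{-k^2/4}$. The other components of $g$ are independent Gaussians of variance 2. Thus $\langle k\rangle=\sqrt\pi$, $\langle k^2\rangle=4$, $\langle 1/k\rangle=\sqrt\pi/2$ and $\langle\ln k\rangle=\ln2-\gamma/2$, with $\gamma$ Euler's constant. We abbreviate $\kappa=\sqrt\pi\,\nu$.

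All asymptotic statements refer to an arbitrary sequence of systems with

$$d\to\infty,\qquad \rho/d\to0,\qquad L/(1+\rho^{-1}d^{-1/2})\to\infty .\tag{2}$$

The last condition says that the box is large compared with the diameter and the mean free path. In particular, the thermodynamic limit may be taken first. We shall prove that $\nu\sim d\rho/\sqrt\pi$ and that

$$h_{KS}/\bar N=(d-1)\left[H(\nu)+o\big(\min\{\nu,\sqrt\nu\}\big)\right],\tag{3}$$

$$H(\nu)=\inf_B\left\langle\frac{B_1B_2}{B_1+B_2}+\frac\nu2\ln\left(1+\frac k{B_1+B_2}+\frac k{B_3+B_4}\right)\right\rangle .\tag{4}$$

The infimum is over all laws of a positive random variable $B$. The $B_i$ are independent copies of $B$, and $k$ is independent of them with density $p$.

The proof has five steps. We write $h_{KS}$ as a determinant, find the static correlations, reduce the determinant to that of an electrical network, show that this network is locally a random tree, and solve the problem on the tree. By passing to subsequences we may suppose that either $\nu$ is bounded or $\nu\to\infty$. The letter $C$ denotes constants independent of $d$, $\rho$ and $L$.

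The first step concerns the deviations $\delta r,\delta v\in\mathbb R^{dN}$. In free flight $\delta\dot r=\delta v$ and $\delta v$ is constant. At a collision $c$ of spheres $i,j$, the rules of Refs. [1,4] can be written as

$$\delta r'=\mathsf O_c\,\delta r,\qquad \delta v'=\mathsf O_c(\delta v+\mathsf K_c\,\delta r),\tag{5}$$

$$u\cdot\mathsf K_cu=k\left|u_{ji}-\frac{\hat n\cdot u_{ji}}{\hat n\cdot g}\,g\right|^2,\qquad u_{ji}=u_j-u_i .\tag{6}$$

Here $\mathsf O_c$ is the reflection that reverses $\hat n\cdot u_{ji}$. The nonzero eigenvalues of the symmetric matrix $\mathsf K_c$ are $2k$, taken $d-2$ times, and $2g^2/k$. Its mean trace is therefore $4\sqrt\pi(d-1)$.

Along the same trajectory we define a *scalar system*, whose quantities carry a tilde. It has one component per sphere, no reflections, and $u\cdot\tilde{\mathsf K}_cu=k(u_j-u_i)^2$. The next two paragraphs apply to both systems, with $D=dN$ or $D=N$ components.

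If $\delta v=\mathsf C\,\delta r$, then $\dot{\mathsf C}=-\mathsf C^2$ in free flight and $\mathsf C'=\mathsf O_c(\mathsf C+\mathsf K_c)\mathsf O_c$ at collisions. Both operations preserve the order of nonnegative matrices. The solutions starting from $0$ and from $\infty$ at time zero satisfy

$$\mathsf C_t^0\le\mathsf C_t^\infty\le\mathsf C_t^0+1/t.\tag{7}$$

Indeed, collisions preserve the upper bound, and free flight does so because $x/(1+sx)$ is subadditive in $x$. Sending the initial time to $-\infty$ thus defines a stationary solution $\mathsf C$. Sinai's formula for semi-dispersing billiards [5], averaged over particle number, energy and momentum, states that $h_{KS}=\langle\operatorname{tr}\mathsf C\rangle$. We define $\tilde h=\langle\operatorname{tr}\tilde{\mathsf C}\rangle$. Let $\mathsf Y(t)$ be the matrix solution with $\mathsf Y(0)=0$ and $\dot{\mathsf Y}(0)=1$, and put

$$F(0)=\ln\left|\det\frac{\mathsf Y(T)}T\right|=\int_0^T\operatorname{tr}(\mathsf C_t^\infty-1/t)\,dt .\tag{8}$$

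The integrand is nonnegative and lies between $\operatorname{tr}\mathsf C-D/t$ and $\operatorname{tr}\mathsf C$. Hence $\langle F(0)\rangle/T$ tends to $h_{KS}$, or to $\tilde h$, as $T\to\infty$.

Now consider the quadratic form

$$Q_\mu(u)=\int_0^T(|\dot u|^2+\mu^2|u|^2)\,dt+\sum_cu(t_c-)\cdot\mathsf K_cu(t_c-),\tag{9}$$

on functions with $u(0)=u(T)=0$ and $u(t_c+)=\mathsf O_cu(t_c-)$. Undoing the reflections turns it into the form of a Schrödinger operator with delta potentials $\hat{\mathsf K}_c$, orthogonally conjugate to the $\mathsf K_c$. Let $G^0_\mu(t,t')\le1/(2\mu)$ be the Dirichlet Green function of $-\partial_t^2+\mu^2$. Let $\mathsf A_\mu$ be the nonnegative matrix with blocks $G^0_\mu(t_c,t_{c'})\hat{\mathsf K}_c^{1/2}\hat{\mathsf K}_{c'}^{1/2}$. The formulas of Gel'fand and Yaglom and of Krein [11] say that

$$F(\mu)\equiv\ln\det(1+\mathsf A_\mu)=\int_0^\infty\frac{\xi(E)\,dE}{E+\mu^2},\tag{10}$$

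and that this agrees with Eq. (8) at $\mu=0$. Here $\xi(E)$ is the number of eigenvalues of $Q_0$ below $E$ with the potentials removed, minus the number with the potentials present. In particular $0\le\xi(E)\le DT\sqrt E/\pi$. We write $f(\mu)=\langle F(\mu)\rangle/(\bar NT)$. In every estimate $T\to\infty$ is taken first, and terms that vanish in this limit are dropped.

The second step is static. Let $\omega$ be the configuration of centers and $U_x$ the unit ball about $x$. Put $\alpha_x=z$ if $\omega\cap U_x=\emptyset$ and $\alpha_x=0$ otherwise. The grand canonical measure obeys the insertion identity

$$\Big\langle\sum_{x\in\omega}\Psi(x,\omega\setminus x)\Big\rangle=\int dx\,\langle\alpha_x\Psi(x,\omega)\rangle .\tag{11}$$

We claim that for each fixed $j$, uniformly over points $x_1,\dots,x_j$ at mutual distances at least 1,

$$(z/n)^j\,P(\omega\cap U=\emptyset)=1+o(1),\qquad U=\textstyle\bigcup_aU_{x_a}.\tag{12}$$

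The left side is the normalized $j$-particle correlation function. The case $j=2$, at contact, gives $\nu\sim d\rho/\sqrt\pi$.

Suppose first that $\zeta=z\omega_d\le e^{o(d)}$. We use the spectral gap criterion of Kondratiev, Kuna and Ohlerich [12], recently developed for hard spheres by Göbel *et al.* [13]. Put $\nabla_x\Theta=\Theta(\omega\cup x)-\Theta(\omega)$ and

$$\mathcal L\Theta=\int\alpha_x\nabla_x\Theta\,dx-\sum_{x\in\omega}(\nabla_x\Theta)(\omega\setminus x).$$

This operator is bounded and self-adjoint, and annihilates only constants. By Eq. (11) its Dirichlet form is $\mathcal D(\Theta)=\int\langle\alpha_x(\nabla_x\Theta)^2\rangle dx$, and a second use of Eq. (11) gives

$$\langle(\mathcal L\Theta)^2\rangle=\mathcal D(\Theta)+\iint_{|x-y|\ge1}\langle\alpha_x\alpha_y(\nabla_x\nabla_y\Theta)^2\rangle+\iint_{|x-y|<1}\langle\alpha_x\nabla_x\Theta\;\alpha_y\nabla_y\Theta\rangle .\tag{13}$$

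The Fourier transform of the unit ball is $\omega_d\Gamma(\frac d2+1)(2/q)^{d/2}J_{d/2}(q)$. It is positive for $q\le d/2$, and its modulus is at most $C\omega_d\sqrt d\,(2/e)^{d/2}$ for larger $q$. So the last term of Eq. (13) is at least $-\mathcal D(\Theta)/2$ for large $d$. It follows that $\operatorname{Var}\Theta\le2\mathcal D(\Theta)$.

Call a quantity negligible if it is exponentially small in $d$. Powers of $\zeta$ do not affect this property. As in Ref. [14], let $\Theta$ be $z$ times the volume of the part of $U$ not excluded by centers outside $U$. Two unit balls whose centers are at least $r$ apart share at most a fraction $(1-r^2/4)^{d/2}$ of their volume. Taking $r=1$, we get $|\nabla_x\Theta|\le z|U_x\cap U|\le j\zeta(3/4)^{d/2}$ for $x\notin U$, while $\nabla_x\Theta=0$ for $x\in U$. Hence $\operatorname{Var}\Theta\le2j^2\zeta^3(3/4)^{d/2}$.

Given the centers outside $U$, those inside form a Poisson process of total mean $\Theta$, conditioned to have no overlap. Taking $r=1/2$ shows that this process has an overlap with probability at most $\zeta^2[j2^{-d}+j^2(15/16)^{d/2}]$. Up to negligible errors we therefore have $\langle\Theta\rangle=n|U|=j\rho$ and

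$$P(\omega\cap U=\emptyset)=\langle e^{-\Theta}\rangle=e^{-j\rho}.$$

For $j=1$ the left side equals $n/z=\rho/\zeta$, which forces $\rho\le2+\ln_+\zeta=o(d)$. The errors are thus small compared with $e^{-j\rho}$. This proves Eq. (12), together with $\zeta\sim\rho e^\rho$. Finally, the density increases with the activity. Comparison with the activity $\zeta'=(\rho+1)e^{\rho+1}$ then shows that conditions (2) imply our supposition on $\zeta$.

The third step compares the gas with $d-1$ copies of the scalar system. Let $N_c$ be the number of collisions in $[0,T]$, with mean $\bar N\nu T/2$. Impose at each collision the condition $\hat n\cdot u_{ji}=0$. On this subspace the reflections act trivially, and the form (9) coincides with $d$ copies of the scalar form. The subspace has codimension at most $N_c$ in both domains, so the min-max principle gives $|\xi-d\tilde\xi|\le N_c$. Since also $0\le\tilde\xi\le N_c$, we have $|\xi-(d-1)\tilde\xi|\le2N_c$. We use this in Eq. (10) for $E>(\nu/d)^2$, and the bound $DT\sqrt E/\pi$ for smaller $E$. The result is

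$$\left|f(0)-f(\mu)-(d-1)[\tilde f(0)-\tilde f(\mu)]\right|\le\nu\left[1+\ln(1+d^2\mu^2/\nu^2)\right].\tag{14}$$

If $\nu\to\infty$ we take $\mu=d$. The bound $F(\mu)\le\sum_c\operatorname{tr}\mathsf K_c/(2\mu)$ shows that $f(d)$ and $(d-1)\tilde f(d)$ are at most $C\nu$. The total error is $O(\nu\ln(2+d^2/\nu))$. This is $o(d\sqrt\nu)$, because $\nu=o(d^2)$.

If $\nu$ is bounded we need more, since $\ln(1/\nu)$ may be arbitrarily large. Let $2\tau_c$ be the distance from $t_c$ to the nearest among $0$, $T$ and the other collision times of the two spheres. Let $r$ be the rank of $\mathsf K_c$. In either system,

$$0\le\sum_c\ln\det\left(1+\frac{\mathsf K_c}{2\mu}\right)-F(\mu)\le r\sum_c\ln\coth(\mu\tau_c).\tag{15}$$

The first inequality is the Hadamard-Fischer inequality. For the second, write $y\cdot\mathsf A_\mu y$ as the supremum over $u$ of $2\sum_cy_c\cdot\hat{\mathsf K}_c^{1/2}u(t_c)$ minus the integral in Eq. (9). Restrict $u$ to sums of functions $u_c$ supported on the colliding pair and on $|t-t_c|<\tau_c$. These supports are disjoint, so $\mathsf A_\mu\ge\bigoplus_c\hat{\mathsf K}_c\tanh(\mu\tau_c)/(2\mu)$, which gives the claim.

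To average Eq. (15), note that at a typical collision the other spheres are in equilibrium, conditioned to avoid two unit balls. That condition has probability at least $1-2\rho\ge1/2$. Until one of the pair is hit, the other spheres move as if the pair were absent. The probability of a hit within time $t$ is thus at most twice the mean number of entries into two freely moving balls, which is at most $Cd\rho t$. The pair itself can meet again around the torus with probability at most $Ct\sqrt d/L\le C\nu t$. The same bounds hold backward in time, so $\langle\ln\coth\mu\tau_c\rangle\le C\nu/\mu$. In particular,

$$\tilde f(\mu)=\frac\nu2\langle\ln(1+k/\mu)\rangle+O(\nu^2/\mu).\tag{16}$$

The single-collision term for the gas exceeds $(d-1)\ln(1+k/\mu)$ by an amount between $0$ and $\ln(g^2/k^2)$, whose mean is $O(\ln d)$. With $\mu=d\nu$, Eqs. (14) and (15) give a total error $O(\nu\ln d)$. In both cases we conclude that

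$$h_{KS}/\bar N=(d-1)\left[\tilde h/\bar N+o\big(\min\{\nu,\sqrt\nu\}\big)\right].\tag{17}$$

The scalar form describes an electrical network. Each world line is a wire with unit resistance per unit time and leakage $\mu^2$ to ground. Each collision is a link of conductance $k$ between two wires.

The fourth step is to find the local statistics of this network. We measure distance by the time spent on lines, links having zero length. Let $\mathcal B_\ell(o)$ be the ball of radius $\ell$ about a point $o$, with its link times and conductances. Define a random tree $\mathcal T$ by starting from one infinite line and attaching new lines at the points of a Poisson process of rate $\nu$. The links have independent conductances with density $p$, and the construction is repeated on each new line. We claim that for fixed $\nu\ell$, and for any functions $\Phi$ with values in $[0,1]$, which may vary along the sequence,

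$$\bar N^{-1}\Big\langle\sum_i\Phi(\mathcal B_\ell(i,t))\Big\rangle=\langle\Phi(\mathcal B_\ell)\rangle_{\mathcal T}+o(1).\tag{18}$$

It suffices to prove the lower bound, since $\Phi$ may be replaced by $1-\Phi$. The argument follows Lanford's, with equilibrium bounds used to reach long times as in Ref. [15]. High dimension takes the place of the Boltzmann-Grad limit.

Take $t=\ell$, so that the ball lies in the time interval $[0,2\ell]$. Its *history* is the smallest set that contains the ball, contains with each point its line back to time zero, and contains with each end of a link the other end. In $\mathcal T$ the history is almost surely finite, since it is generated by branching processes run for finite times. It consists of segments $[0,s_a]$, $a=1,\dots,m$, joined by $m-1$ links. We label the lines breadth first, with the children of each line in chronological order. For a given shape, the $s_a$ are functions of the link times, and the history has probability

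$$e^{-\nu\sum_as_a}\prod_c\nu\,dt_c\,p(k_c)\,dk_c .\tag{19}$$

We may restrict attention to finitely many shapes, at an arbitrarily small cost in probability.

To realize a history with spheres, choose the position of the root, the $m$ initial velocities, and a time $t_c$ and normal $\hat n_c$ for each link $c=(a,b)$. Apply the collision law at the links in chronological order, and fix the positions by $r_b(t_c)-r_a(t_c)=\hat n_c$. Keep only the choices for which every $k_c=-\hat n_c\cdot(v_b-v_a)(t_c-)$ is positive. Each link joins two previously unconnected groups, whose relative translation has volume element $k_c\,dt_c\,d\hat n_c$. The Jacobian from these parameters to the initial state $Z$ is therefore $\prod_ck_c$.

We shall also attach further spheres, one at a time and at increasing times $t$. Each is placed at $r_a(t)+\hat n$ for an existing sphere $a$, with a velocity $v$, and is scattered if it is incoming. We call the result a *diagram*. We regard it as random, with uniform times of order $1/\nu$, uniform normals and Maxwellian velocities, and with a fixed number of spheres. The symbols $o_P$ and $O_P$ refer to this law.

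With probability tending to one, a diagram has no contacts other than the prescribed ones. To see this, note that the normals and the vectors $v_a/\sqrt d$, with $v_a$ the initial velocities, are asymptotically orthonormal. Each $k_c$ is asymptotically a Gaussian of variance 2, so every velocity stays within $O_P(1)$ of its initial value.

For a linked pair, the other collisions change $\hat n_c\cdot(v_b-v_a)$ by only $o_P(1)$. This quantity is therefore positive at all times after $t_c$, and negative at all earlier times if both spheres then exist. So $\hat n_c\cdot(r_b-r_a)>1$ for $t\ne t_c$. For an unlinked pair, the separation at any time is a sum along the path that joins them in the tree,

$$\sum_c\pm\hat n_c+\sum_a\Delta_a\,[v_a+O_P(1)],$$

where the $\Delta_a$ are time differences. There are at least two normals in the sum, so its square is at least $[1-o_P(1)](2+d\sum_a\Delta_a^2)>1$. All separations are $O_P(1+\sqrt d/\nu)$, so by (2) the periodic images play no part.

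It remains to find the probability that the surrounding gas does not interfere. Round each $s_a$ up to the next multiple $\bar s_a$ of $\delta/\nu$, and fix one of the finitely many possible lists $(\bar s_a)$. Call sphere $a\le m$ *protected* until time $\bar s_a$, and all other spheres unprotected. For a state at time $t$, let $\chi_t$ be the indicator that there is no overlap and that no protected sphere later collides with an unprotected one. For a state $Z$ of $j\ge m$ spheres define

$$w(t,Z)=(z/n)^j\langle\chi_t(Z\cup\omega)\rangle,\tag{20}$$

where $\omega$ now includes velocities. By Eq. (12), $0\le w\le1+o(1)$ uniformly for each fixed $j$. At $s^*=\max\bar s_a$ we have $w=1+o(1)$ for every nonoverlapping $Z$.

Let $Z_t$ be the motion of the $j$ spheres in isolation, with $Z_s=Z$, and suppose that it has no forbidden collision after time $s$. Then

$$w(s^*,Z_{s^*})-w(s,Z)=d\rho\int_s^{s^*}dt\sum_{a=1}^j\big\langle\beta_a\,w(t,Z_t\cup(r_a+\hat n,v))\big\rangle_{\hat n,v}.\tag{21}$$

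Here $\beta_a=\hat n\cdot(v-v_a)$ if $a$ is unprotected, and $\beta_a$ is the positive part of this quantity if $a$ is protected. An incoming pair is scattered before $w$ is evaluated.

To derive Eq. (21), take a test function $\psi$ supported on such $Z$. For each ordered $j$-tuple in the equilibrium gas, carry its state at time $t$ back to time $s$ by the isolated motion, evaluate $\psi$ there, and multiply by $\chi_t$. By Eq. (11), the mean of the sum over tuples is $n^j$ times the Maxwellian integral of $\psi(Z)w(t,Z_t)$.

Each summand changes only when a member $a$ of the tuple collides with an outside sphere. Its value after that collision gives, by the flux formula, the part of Eq. (21) with $\beta_a>0$. Its value before the collision is zero if $a$ is protected, and otherwise gives the part with $\beta_a<0$. This proves Eq. (21) for almost every $Z$, and for all rational $s$ at once.

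The identity extends to almost every outgoing contact state, such as arises in a diagram. Indeed, the subsequent motion of $Z\cup\omega$ is regular for almost every $\omega$, so $\chi$ is locally constant there. By dominated convergence, $w(t,Z_t)$ is then right-continuous.

Since $|v_a|^2/d\to1$, we have $d\rho\langle|\beta_a|\rangle\le2\nu[1+o_P(1)]$. Moreover $d\rho\langle\beta_a\rangle$ is zero for an unprotected sphere and $\nu[1+o_P(1)]$ for a protected one. Hence

$$w_0(t)=\exp\Big[-\nu\sum_a(\bar s_a-t)_+\Big]$$

satisfies Eq. (21) up to $o_P(1)$.

Consider the diagrams of $j$ spheres generated by iterating Eq. (21). Let $e_j(\tau)$ be the least number such that $|w-w_0|\le e_j(\tau)+o_P(1)$ at the last attachment time $t$, whenever $\nu t\ge\tau$. It is nonincreasing in $\tau$ and at most 1. With high probability the diagrams have no unintended contacts, so Eq. (21) applies to them. The weights $\beta_a$ have second moments $O_P(1)$, so $o_P(1)$ errors remain $o_P(1)$ after averaging. We obtain

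$$e_j(\tau)\le2j\int_\tau^{\nu s^*}e_{j+1}(\tau')\,d\tau' .\tag{22}$$

Suppose that all the $e_j$ vanish beyond $\tau_1$. Iterating $r$ times gives $e_j(\tau)\le2^j[4(\tau_1-\tau)]^r$, so they also vanish for $\tau>\tau_1-1/4$. Starting from $\tau_1=\nu s^*$, finitely many such steps reach $\tau=0$. Thus $w(0,Z)=e^{-\nu\sum_a\bar s_a}+o_P(1)$ for the original $m$ spheres.

If these spheres have no unintended contacts in isolation and $\chi_0=1$, they realize the prescribed history in the full gas. By Eq. (11), the contribution of this history to the left side of Eq. (18) is then at least the average of

$$\Phi\;w(0,Z)\prod_cd\rho\,(k_c)_+\,dt_c$$

over those normals and velocities that produce no unintended contact. Given the times and normals, the $k_c$ are jointly Gaussian, with covariance tending to twice the identity. Their law thus converges in total variation, and $d\rho\,k\,e^{-k^2/4}/(2\sqrt\pi)\sim\nu p(k)$. We recover the weight (19), up to a factor no smaller than $e^{-m\delta}$. Letting $\delta\to0$ proves Eq. (18).

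The fifth step evaluates the determinant on the tree, in the spirit of Lyons's tree entropy [16]. For $\mu>0$ let $G_\mu(o)=\sup_uu(o)^2/Q_\mu(u)$ be the diagonal Green function of a network. If two networks agree on $\mathcal B_\ell(o)$, then

$$G'_\mu(o)\ge\frac{G_\mu(o)}{1+(\mu\ell)^{-2}},\tag{23}$$

and the same holds with their roles exchanged, whatever the conductances. To prove this, let $u$ be the Green function of the first network with source at $o$, so that $u(o)=Q_\mu(u)=G_\mu(o)$. Let $\eta=(1-\operatorname{dist}(o,\cdot)/\ell)_+$. Since $\eta$ has the same value at both ends of a link,

$$Q_\mu(\eta u)=Q_\mu(u,\eta^2u)+\int\dot\eta^2u^2\le G_\mu(o)\,[1+(\mu\ell)^{-2}].$$

Using $\eta u$ as a trial function in the second network gives Eq. (23).

Cut the root line of $\mathcal T$ at $o$, and let $B^*$ be the conductance to ground of one half. Then $\langle G_\mu(o)\rangle_{\mathcal T}=\langle1/(B_1^*+B_2^*)\rangle$. For a general positive random variable $B$ write $S=B_1+B_2$. With $S,S',k$ independent, put

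$$\mathcal E_\mu(B)=\Big\langle\frac{B_1B_2+\mu^2}{S}\Big\rangle,\qquad W(S,S')=\Big\langle\ln\Big(1+\frac kS+\frac k{S'}\Big)\Big\rangle,$$

$$\mathcal P_\mu(B)=\mathcal E_\mu(B)+\frac\nu2W(S,S),\qquad H_\mu=\inf_B\mathcal P_\mu(B).\tag{24}$$

In $W(S,S)$ the arguments are independent copies, so $H_0=H$. We now show that $B^*$ attains this infimum.

Take any $B$ with $\mathcal P_\mu(B)<\infty$. Ground a half-line at Poisson times through independent conductances $X=(1/k+1/S)^{-1}$, and let $B'$ be its total conductance. As the end point advances, $B'$ obeys $\dot B'=\mu^2-B'^2$ between jumps of size $X$. This is a process of the kind studied by Frisch and Lloyd [17]. It has finite moments, because an exponential trial function gives $\mu\le B'\le\mu+\sum_ck_ce^{-2\mu|t_c|}$. By stationarity, $\phi(s)=\langle e^{-sB'}\rangle$ satisfies

$$\phi''=q\phi,\qquad q(s)=\mu^2+\nu\,\frac{1-\langle e^{-sX}\rangle}s .$$

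Hence $\phi$ minimizes $\int_0^\infty(\psi'^2+q\psi^2)\,ds$ among bounded functions with $\psi(0)=1$. If $\psi$ is the Laplace transform of a positive variable $B''$, then by Frullani's formula this integral equals

$$\mathcal E_\mu(B'')+\nu\langle\ln(1+X/S'')\rangle=\mathcal E_\mu(B'')+\nu W(S,S'')-\nu\langle\ln(1+k/S)\rangle .$$

Comparing $B'$ with $B$, we find $\mathcal E_\mu(B')+\nu W(S,S')\le\mathcal E_\mu(B)+\nu W(S,S)$. On the other hand, the representation

$$\ln(1+x+y)=\int_0^\infty e^{-t}(1-e^{-tx}e^{-ty})\,\frac{dt}t$$

shows that $W(S,S)+W(S',S')\le2W(S,S')$. Together these inequalities give $\mathcal P_\mu(B')\le\mathcal P_\mu(B)$.

After $j$ iterations of the map $B\mapsto B'$, we have the conductance of the half-tree whose lines of generation $j$ are replaced by conductances to ground. Each ball in the tree is finite, so by Eq. (23) these conductances converge almost surely to $B^*$. Fatou's lemma gives $\mathcal P_\mu(B^*)\le\mathcal P_\mu(B)$, as required.

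We draw three consequences. First, $H_\mu$ is concave in $\mu^2$, with supergradient $\langle1/S^*\rangle$. Replacing $B$ by $B+\mu$ shows that $H\le H_\mu\le H+\mu$. Therefore

$$H_\mu-H=\int_0^\mu2a\,\langle G_a(o)\rangle_{\mathcal T}\,da .\tag{25}$$

Second, stationarity gives $\langle B^{*2}\rangle=\mu^2+\nu\langle X\rangle\le\mu^2+2\nu\langle B^*\rangle$, so $\langle B^*\rangle\le\mu+2\nu$. For any $B$ with Laplace transform $\psi$ we have $\mathcal E_\mu(B)=\int(\psi'^2+\mu^2\psi^2)\,ds\ge\mu$. The logarithm in $W$ is convex in $(S,S')$. Using Jensen's inequality for a lower bound and the trial value $B=\mu$ for an upper bound, we get

$$H_\mu-\mu=\frac\nu2\langle\ln(1+k/\mu)\rangle+O(\nu^2/\mu).\tag{26}$$

Third, $B^*\ge\mu$ and $\ln(1+x)\ge x-x^2/2$ give $H_\mu\ge\mathcal E_{\sqrt\kappa}(B^*)-\nu/\mu^2$. Choosing $\mu=\nu^{1/3}$ for a lower bound and $B=\sqrt\kappa$ for an upper bound, we obtain

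$$\sqrt\kappa-2\nu^{1/3}\le H(\nu)\le\sqrt\kappa .\tag{27}$$

We can now complete the proof for bounded $\nu$. Differentiating Eq. (10) in $\mu$ gives the trace of a difference of resolvents, so that

$$\tilde f(0)-\tilde f(\mu)=\int_0^\mu[1-2a\,\mathcal G(a)]\,da,\tag{28}$$

where $\mathcal G(a)$ is the mean of $G_a(i,t)$ over spheres and times. We have $0\le2aG_a\le1$. By Eq. (23), $2aG_a$ differs by at most $(a\ell)^{-2}$ from a function of $\mathcal B_\ell$. Equation (18) then shows that $a[\mathcal G(a)-\langle G_a\rangle_{\mathcal T}]\to0$ for each fixed $a/\nu$.

Take $\mu=M\nu$ with $M$ fixed. By dominated convergence and Eq. (25), the right side of Eq. (28) is $H-(H_\mu-\mu)+o(\nu)$. By Eqs. (16) and (26), $\tilde f(\mu)$ and $H_\mu-\mu$ differ by $O(\nu/M)$. Letting $M\to\infty$ gives $\tilde h/\bar N=H(\nu)+o(\nu)$.

For $\nu\to\infty$ we must show that $\tilde h\sim\bar N\sqrt\kappa$. Stationarity of $\operatorname{tr}\tilde{\mathsf C}$ gives $\langle\operatorname{tr}\tilde{\mathsf C}^2\rangle=\bar N\kappa$, so $\tilde h\le\bar N\sqrt\kappa$ by the Cauchy-Schwarz inequality. The lower bound adapts an argument of Refs. [6,18].

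The matrix $\mathsf R=(\tilde{\mathsf C}^\infty)^{-1}$ grows at unit rate in free flight and decreases at collisions. At a collision, $\ln\det\dot{\mathsf Y}$ increases by $-\ln(1-\operatorname{tr}\tilde{\mathsf K}_c\mathsf R')\ge\operatorname{tr}\tilde{\mathsf K}_c\mathsf R'$, where $\mathsf R'$ is the outgoing value. Also $\ln\det\dot{\mathsf Y}(T)-\tilde F(0)=\ln\det(T\tilde{\mathsf C}^\infty_T)$, whose mean is at most $\bar N\ln(1+\kappa T^2)$ by Jensen's inequality. Up to terms of mean $O(\bar N\ln T)$, then, $\tilde F(0)$ is bounded below both by $\sum_c\operatorname{tr}\tilde{\mathsf K}_c\mathsf R'$ and by $\int_\Delta^T\operatorname{tr}\mathsf R^{-1}dt$, for any fixed $\Delta>0$.

Divide time into windows of length $\Delta$. For one window let $\Lambda$ be the sum of its $\tilde{\mathsf K}_c$, and let $\mathsf X=\mathsf R+\Delta$ at its end. Then $\mathsf R\ge\mathsf X-2\Delta$ in this window and $\mathsf R\le\mathsf X$ in the next. Adding the two lower bounds, and using $\operatorname{tr}\Lambda\mathsf X+\Delta\operatorname{tr}\mathsf X^{-1}\ge2\operatorname{tr}\sqrt{\Delta\Lambda}$, we find

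$$\tilde h\ge\big\langle\operatorname{tr}\sqrt{\Lambda/\Delta}\big\rangle-\bar N\kappa\Delta .\tag{29}$$

Hölder's inequality gives $(\sqrt\Lambda)_{ii}\ge\Lambda_{ii}^{3/2}/[(\Lambda^2)_{ii}]^{1/2}$. If the partners of sphere $i$ in the window are distinct, then $\Lambda_{ii}=\sum k_c$ and $(\Lambda^2)_{ii}=(\sum k_c)^2+\sum k_c^2$. Take $\Delta=M/\nu$. By Eq. (18), the partners are asymptotically distinct and the $k_c$ form a Poisson sample of mean size $M$. The law of large numbers then gives $\tilde h/\bar N\ge(1-\epsilon_M-o(1))\sqrt\kappa-\sqrt\pi M$, where $\epsilon_M\to0$ as $M\to\infty$. With Eqs. (17) and (27), this completes the proof of Eq. (3).

To compare with Eq. (1) we now expand $H$ at low density. Rescaling $B$ by $\nu$ gives

$$\frac{2H(\nu)}\nu+\ln\nu=\inf_B\left\{2\mathcal E_0(B)+\left\langle\ln\left(\nu+\frac kS+\frac k{S'}\right)\right\rangle\right\},$$

where $S'$ is an independent copy of $S$. The right side increases with $\nu$, so its limit at zero is obtained by setting $\nu=0$ inside the infimum. The rescaled variables $B^*$ with $\mu\to0$ form a minimizing sequence, with mean at most $2+o(1)$. The slope of the right side is therefore at most $\langle1/k\rangle\langle SS'/(S+S')\rangle\le\sqrt\pi$. Thus, for every $\nu>0$,

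$$H(\nu)=\frac\nu2\left[-\ln\nu+\ln2-\frac\gamma2+c+\vartheta\sqrt\pi\,\nu\right],\qquad0\le\vartheta\le1,\tag{30}$$

$$c=\inf_\phi\int_0^\infty\left[2\phi'^2+\frac{2\phi^2-\phi^4-e^{-s}}s\right]ds .\tag{31}$$

Here $\phi$ runs over the Laplace transforms of positive random variables, and we have again used Frullani's formula. The Euler-Lagrange equation of this functional is $s\phi''=\phi-\phi^3$.

The constant $c$ can be enclosed closely in closed form:

$$\gamma+\ln\frac85-\frac{35}{420}\;\le\;c\;\le\;\gamma+\ln\frac85-\frac{31}{420}.\tag{32}$$

The upper bound is the value of the integral at $\phi=(1+5s/8)^{-2}$. For the lower bound, put $\mathcal M=\phi^{5/2}$ and $\mathcal M'=\frac52\phi^{3/2}$, and use $\phi$ as the variable of integration. The integral in Eq. (31) becomes

$$\gamma+\int_0^1\left[2|\phi'|+\frac{2\phi^2-\phi^4-\mathcal M}{s|\phi'|}+\mathcal M'\ln s\right]d\phi .$$

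Apply $x\ge\mathcal M'+\mathcal M'\ln(x/\mathcal M')$ to each of the first two terms. Both $s$ and $\phi'$ cancel, and with $y=\sqrt\phi$ we are left with

$$c\ge2+\gamma+\int_0^15y^4\ln\frac{8(1-y)(2+y+y^2+y^3)}{25y^2}\,dy .$$

The logarithmic derivative of $2+y+y^2+y^3$ is at most $6/5$ on $[0,1]$, since $(1-y)(7+3y-6y^2)\ge0$ there. This polynomial is thus at least $5e^{-6(1-y)/5}$. The integral is then at least $\ln\frac85-\frac{137}{60}+\frac25-\frac15$, which gives Eq. (32).

Equation (3) holds along every sequence (2), so we may take $L\to\infty$ first, then $\rho\to0$, and then $d\to\infty$. With the density measured by $\nu$, the constant term in Eq. (1) therefore tends to

$$b=\ln2-\gamma/2+c,\qquad1.368<b<1.378 .$$

Table I compares $c$ with the earlier approximations, evaluated at large $d$ from Eqs. (46), (37) and (52) of Ref. [4]. All three lie strictly below the exact value. The position deviations neglected in Ref. [1] contribute between $0.54$ and $0.56$, where that paper gave a crude estimate of $\ln2$.

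The simulations quoted in Ref. [4] exceed its first scheme by $0.11$ for disks and $0.13$ for spheres. Equation (32) puts this difference between $0.15$ and $0.17$ at $d=\infty$. The trend is consistent, although these data do not test the limit.

At the other end of the crossover, $1/d\ll\rho\ll d$, Eqs. (3) and (27) give $h_{KS}/\bar N\sim d^{3/2}\rho^{1/2}$. In this range we can also determine the Lyapunov spectrum. The $dN$ largest exponents satisfy

$$\Big\langle\sum_{j=1}^{dN}\big|\lambda_j-\sqrt{d\rho}\big|\Big\rangle=o\big(d\bar N\sqrt{d\rho}\big).\tag{33}$$

To see this, recall that $\kappa\sim d\rho$, and note that $\langle\operatorname{tr}(\tilde{\mathsf C}-\sqrt\kappa)^2\rangle=2\bar N\kappa-2\sqrt\kappa\,\tilde h=o(\bar N\kappa)$. Start both matrix equations from zero a time $t=1/(\epsilon\sqrt\kappa)$ earlier. By Eq. (7) the solutions are within $\epsilon\sqrt\kappa$ of the stationary ones. The rank of the difference between the solution for the gas and $d$ copies of the scalar solution is unchanged in free flight, and grows by at most 4 per collision. Its mean is thus at most $2\bar N\nu t=o(d\bar N)$.

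It follows that on average only $o(d\bar N)$ eigenvalues of $\mathsf C$ lie below $(1-2\epsilon)\sqrt\kappa$. Since $\mathsf C\ge0$ and $\langle\operatorname{tr}\mathsf C\rangle\sim d\bar N\sqrt\kappa$, we get $\langle\operatorname{tr}(\mathsf C-\sqrt\kappa)_+\rangle=o(d\bar N\sqrt\kappa)$.

The exponents on the invariant subspace $\delta v=\mathsf C\,\delta r$ are nonnegative and have mean sum $h_{KS}$, so they are the $dN$ largest. There $\delta\dot r=\mathsf C\,\delta r$, and an $r$-dimensional volume grows at a rate of at most $r\sqrt\kappa+\operatorname{tr}(\mathsf C-\sqrt\kappa)_+$. Hence $\langle\sum_j(\lambda_j-\sqrt\kappa)_+\rangle=o(d\bar N\sqrt\kappa)$. Together with the value of $h_{KS}$, this proves Eq. (33).

In conclusion, we have obtained the KS entropy of the Newtonian hard-sphere gas in high dimension at every density with $2^d\varphi=o(d)$. The density expansion is replaced by the single function (4), whose two limits are the logarithmic law, with its constant term determined, and a square-root law with an asymptotically flat spectrum. The result does not give $b$ for $d=2$ or $3$, where the reflections and the exceptional eigenvalue of $\mathsf K_c$ cannot be neglected. Nor does it cover densities with $2^d\varphi$ of order $d$, where the glass transition is predicted [8]. There the error term in Eq. (14) is as large as the entropy itself, and one must expect repeated collisions of the same pair to matter.

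**TABLE I.** The constant $c$ of Eq. (30) in the limit of large dimension.

| Method | $c$ |
|---|---|
| Position deviations neglected [1] | $1-\gamma\approx0.423$ |
| First scheme of Ref. [4] | $2\ln2-\gamma\approx0.809$ |
| Second scheme of Ref. [4] | $\approx0.895$ |
| Exact, Eqs. (31) and (32) | $0.963<c<0.974$ |
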